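\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cthm}{Classical Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{exa}[equation]{Example}

\newcommand{\opn}{\operatorname}
\newcommand{\mrm}{\mathrm}
\newcommand{\mf}{\mathfrak}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\RG}{\mrm{R}\Gamma}
\newcommand{\amp}{\opn{amp}}
\newcommand{\tr}{\opn{tr}}
\newcommand{\dv}{\opn{div}}

\begin{document}

\title[Knutson's conjectures]{Cohen-Macaulay DG-rings and Knutson's conjectures on the upper-upper scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the amplitude inequality for local cohomology of commutative DG-rings, we prove Knutson's conjecture that the irreducible components of the upper-upper scheme, and their unions over lower Bruhat intervals, are Cohen-Macaulay. This conjecture was posed as a sharpening of the Artin-Hochster conjecture on commuting matrices. We show that the components are normal, compute their Hilbert series, and find the equations of their unions over upper sets. The equations that Knutson proposed for a single component are correct for the longest permutation, but not in general. We also prove his conjecture on the diagonal commutator scheme for every simple Lie algebra.
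\end{abstract}

\setcounter{tocdepth}{1}
\setcounter{section}{-1}
\maketitle
\tableofcontents

\section{Introduction}

Pairs of commuting matrices have long been a test case for the Cohen-Macaulay property. Artin and Hochster conjectured that the scheme they form is reduced and Cohen-Macaulay. Knutson \cite{Kn} degenerated the commuting variety to one component of a complete intersection with $n!$ components, and conjectured that all of these components are equally well behaved. This paper studies his conjectures by means of derived commutative algebra.

We work over $\C$, as does \cite{Kn}. Let $M$ be the space of $n\times n$ matrices, and let $B$ be the group of invertible upper triangular matrices. Let $W=S_n$, with its Bruhat order, length function $\ell$ and longest element $w_0$. We identify $w\in W$ with the matrix sending $e_j$ to $e_{w(j)}$. The \textbf{upper-upper scheme} is
\[
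E=\{(X,Y)\in M\times M \mid XY \text{ and } YX \text{ are upper triangular}\}.
\]
Put $a_i=(XY)_{ii}$ and $b_i=(YX)_{ii}$. Let $E_w^\circ\subseteq E$ be the locus where $X\in BwB$, and let $E_w$ be its closure. For $\Omega\subseteq W$, put $E_\Omega=\bigcup_{w\in\Omega}E_w$. These subsets carry their reduced structures.

\begin{cthm}[{\cite[Theorems 2 and 3]{Kn}}]\label{cthm}
The scheme $E$ is a reduced complete intersection of dimension $n^2+n$. Its irreducible components are the varieties $E_w$, for $w\in W$.
\end{cthm}

The last section of \cite{Kn} makes four conjectures, which we label in their order of appearance.
\begin{itemize}
\item[(K1)] The subscheme $E_w\subseteq E$ is defined by the equations $a_{w(j)}=b_j$ and the rank conditions expressing $X\in\overline{BwB}$ and $Y\in\overline{Bw^{-1}B}$. The rank conditions alone define $\bigcup_{v\le w}E_v$.
\item[(K2)] Every $E_w$, and every union $\bigcup_{v\le w}E_v$, is Cohen-Macaulay.
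\item[(K3)] For a reductive Lie algebra $\mf g$ with Cartan subalgebra $\mf h$, the \textbf{diagonal commutator scheme} $\cD=\{(x,y)\in\mf g\times\mf g\mid [x,y]\in\mf h\}$ is a reduced complete intersection with two components.
\item[(K4)] (Attributed to Tao.) For $\mf g=\mf{gl}_n$, the non-commuting component of $\cD$ is defined by the maximal minors of the matrix whose columns are the diagonals of $X^i$ and $Y^i$, for $0\le i<n$.
\end{itemize}

Much is now known about the commuting scheme itself. Ginzburg \cite{Gi} proved that its normalization is Cohen-Macaulay. Proofs of the Artin-Hochster conjecture were announced in \cite{Ch,SXY}, and Sempliner and Yang \cite{SY} recently proved normality and Cohen-Macaulayness for reductive Lie algebras, including results in positive characteristic. These properties do not pass to degenerations, so none of this gives (K2), even for $w_0$.

The closest earlier results concern the open set where $X$ is invertible. There $E_w$ is smoothly equivalent to a component of the Steinberg variety $\widetilde{\mf{gl}}_n\times_{\mf{gl}_n}\widetilde{\mf{gl}}_n$. Such components are Cohen-Macaulay by Bezrukavnikov and Riche \cite{BR}, and normal by Breuil, Hellmann and Schraen \cite{BHS}. These theorems do not reach the vertex of the cone $E_w$, and we do not use them.

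Our main result proves (K2) in a stronger form. We call $\Omega\subseteq W$ an \textbf{upper set} if $v\in\Omega$ and $v\le w$ imply $w\in\Omega$. The complement of an upper set is a \textbf{lower set}.

\begin{thm}\label{thm:A}
For every $w\in W$, the variety $E_w$ is normal and Cohen-Macaulay. If $\Omega\subseteq W$ is a lower set or an upper set, then $E_\Omega$ is Cohen-Macaulay.
\end{thm}

The proof also produces equations. They involve polynomials $\sigma_w(a,b)$, recalled in Section \ref{sec:schubert}, which are the double Schubert polynomials up to reindexing.

\begin{thm}\label{thm:B}
If $\Omega$ is an upper set, then the ideal of $E_\Omega$ in $E$ is generated by the $\sigma_w(a,b)$ with $w\notin\Omega$. In particular, the ideal of $E_{w_0}$ in $E$ is generated by the elements $a_{n+1-j}-b_j$, so (K1) holds for $w_0$.
\end{thm}

Both theorems are proved in Section \ref{sec:main}. They imply the Artin-Hochster conjecture for $\mf{gl}_n(\C)$, and they determine an initial ideal of the commutator ideal (Corollary \ref{cor:comm}).

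A separate and more elementary argument settles (K3), whose count of components is correct exactly when $[\mf g,\mf g]$ is simple. The case of $\mf{gl}_n$ is due to Knutson \cite{Kn} and Young \cite{Yo}.

\begin{thm}\label{thm:C}
If $\mf g$ is reductive with $k$ simple factors, then $\cD$ is a reduced complete intersection with $2^k$ irreducible components.
\end{thm}

The first assertion of (K1) is false for $n\ge4$, and (K4) is false for $n=4$. We do not decide the second assertion of (K1).

The proof of Theorem \ref{thm:A} starts from Shaul's inequality $\amp(A)\le\amp(\RG_{\mf m}(A))$ for a noetherian local DG-ring \cite{Sh}. We attach to $w$ a DG-ring $A_w$, the derived global sections of a logarithmic critical locus. Its dualizing DG-module can be computed, and its local cohomology turns out to lie in one degree. The inequality then forces $A_w$ to be an ordinary Cohen-Macaulay ring, which is the normalization of $E_w$. A count of Hilbert series shows that $E_{w_0}$ equals its normalization, and residue maps carry this down to every $w$.

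Several ingredients have precedents. Ginzburg \cite{Gi} described a normalization as the direct image of a Koszul DG-algebra, using Saito's theory of Hodge modules. The duality and vanishing argument of Section \ref{sec:dg} is modelled on that circle of ideas. The recursion in Section \ref{sec:hilb} is the one satisfied by motivic Chern classes of Schubert cells \cite{AMSS}; for its analogue on multidegrees, see \cite{KZ}. Our counterexample to (K1) adapts one found by Mowlavi \cite{Mo} for the Steinberg variety.

Section \ref{sec:prel} collects the results that we quote, and Section \ref{sec:codim} describes $E$ in codimension one. The DG-rings $A_w$ are constructed in Section \ref{sec:dg}, and their Hilbert series are found in Section \ref{sec:hilb}. Section \ref{sec:main} combines these results. Theorem \ref{thm:C} is proved in Section \ref{sec:diag}, and the two counterexamples are in Section \ref{sec:rem}.

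\numberwithin{equation}{section}

\section{Preliminaries}\label{sec:prel}

Throughout, $N=n^2+n$ and $m=\binom n2$. The simple reflections of $W$ are $s_1,\dots,s_{n-1}$. We write $\mf b$ and $\mf n$ for the upper triangular and strictly upper triangular matrices. The coordinate rings of $E$ and $E_w$ are $R$ and $R_w$.

\subsection{An amplitude criterion}

DG-rings are commutative and cohomologically graded. The amplitude of a complex is the difference between the largest and smallest degrees in which it has cohomology.

\begin{thm}[{\cite[Corollary 2.16 and Theorem 4.1]{Sh}}]\label{thm:shaul}
Let $(A,\mf m)$ be a non-positive noetherian local DG-ring with bounded cohomology. Then
\[
\sup\RG_{\mf m}(A)=\dim \mrm H^0(A),\qquad \amp(A)\le\amp(\RG_{\mf m}(A)).
\]
\end{thm}

We use it in the following form, which is a relative of the acyclicity lemma.

\begin{prop}\label{prop:crit}
Let $P$ be a polynomial ring in $e$ variables over $\C$. Let $A$ be a non-positive DG-ring over $P$ whose total cohomology is a nonzero finitely generated $P$-module. Suppose that
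\[
\dim\mrm H^0(A)\le e-c,\qquad \opn{Ext}^i_P(A,P)=0\quad\text{for } i>c.
\]
Then $A$ is quasi-isomorphic to $\mrm H^0(A)$, and this ring is Cohen-Macaulay of pure dimension $e-c$.
\end{prop}
\begin{proof}
Let $\mf m$ be a maximal ideal of $\mrm H^0(A)$, lying over the maximal ideal $\mf p$ of $P$. Local duality over $P_{\mf p}$ gives $\mrm H^i_{\mf p}(A)=0$ for $i<e-c$. The complex $\RG_{\mf m}(A_{\mf m})$ is a direct summand of $\RG_{\mf p}(A)$. By Theorem \ref{thm:shaul}, its top degree is $\dim\mrm H^0(A)_{\mf m}\le e-c$. So it is concentrated in degree $e-c$. The amplitude inequality gives $\amp(A_{\mf m})=0$, and the depth and dimension of $\mrm H^0(A)_{\mf m}$ both equal $e-c$.
\end{proof}

\subsection{Logarithmic vanishing}

The next statement is the logarithmic Akizuki-Nakano theorem for $\mathbb Q$-divisors; see \cite[\S6]{EV} and \cite{AMPW}.

\begin{thm}\label{thm:EV}
Let $V$ be a smooth projective variety, let $F=\sum F_i$ be a simple normal crossing divisor on $V$, and let $L$ be a line bundle. Suppose that $L(\sum\delta_iF_i)$ is ample for some rational numbers $0<\delta_i<1$. Then
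\[
\mrm H^k(V,\Omega^p_V(\log F)\otimes L)=0\quad\text{for } p+k>\dim V.
\]
\end{thm}

Suppose that $L(\sum\delta_iF_i)$ is only ample relative to a morphism $\pi$ from $V$ to a projective space. Twist $L$ by a high power of $\pi^*\cO(1)$. Serre's theorems and the Leray spectral sequence then give
\begin{equation}\label{eqn:relEV}
\mrm R^k\pi_*(\Omega^p_V(\log F)\otimes L)=0\quad\text{for } p+k>\dim V.
\end{equation}

\subsection{Schubert polynomials}\label{sec:schubert}

For $b\in\C^n$, define $wb$ by $(wb)_{w(j)}=b_j$. A pair $i<j$ with $w(i)<w(j)$ is a \textbf{non-inversion} of $w$. This is equivalent to $w(i\,j)>w$.

\begin{lem}\label{lem:sigma}
There are homogeneous polynomials $\sigma_w(a,b)$ of degree $m-\ell(w)$ such that $\sigma_w(vb,b)=0$ unless $v\le w$, and
\[
\sigma_w(wb,b)=\pm\prod_{i<j,\ w(i)<w(j)}(b_i-b_j).
\]
\end{lem}
\begin{proof}
For the identity, take $\sigma_1=\prod_{i<j}(a_i-b_j)$. If $w=s_iv>v$, put
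\[
\sigma_w(a,b)=\frac{\sigma_v(a,b)-\sigma_v(s_ia,b)}{a_i-a_{i+1}}.
\]
If $\sigma_w(ub,b)\ne0$, then $u\le v$ or $s_iu\le v$, so $u\le w$. At $a=wb$, the numerator is $-\sigma_v(vb,b)$. The denominator cancels the factor belonging to the unique non-inversion of $v$ which is an inversion of $w$.
\end{proof}

\section{The upper-upper scheme in codimension one}\label{sec:codim}

The group $B\times B$ acts on $E$ by $(g,h)(X,Y)=(gXh^{-1},hYg^{-1})$, and it fixes the functions $a_i,b_i$. It has finitely many orbits on $M$. The tangent space to the orbit of $X$ consists of the matrices $\xi X-X\eta$ with $\xi,\eta\in\mf b$, and
\begin{equation}\label{eqn:moment}
\tr\bigl(Y(\xi X-X\eta)\bigr)=\tr(\xi XY)-\tr(\eta YX).
\end{equation}

\begin{lem}\label{lem:basic}
The following hold.
\begin{enumerate}
\item The fibers of $b:E\to\C^n$ have dimension at most $n^2$.
\item The set $E_w^\circ$ is open in $E_w$ and is a vector bundle over $BwB$. The map $b$ is linear and surjective on each fiber, and $a=wb$ on $E_w$.
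\item The number $\dim T_{(X,Y)}E-N$ is the dimension of
\[
\{(\xi,\eta)\in\mf n\times\mf n\mid \xi X=X\eta,\ Y\xi=\eta Y\}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) On $E$, the vector $a$ is a permutation of $b$. For fixed $\xi,\eta\in\mf b$, the right side of (\ref{eqn:moment}) depends only on $a$ and $b$. So for fixed $X,a,b$, the possible $Y$, if there are any, form a coset of the conormal space to the orbit of $X$. Each orbit therefore contributes dimension at most $n^2$.

(2) The orbit $BwB$ is open in its closure. The fiber over $X=w$ is given by $Yw\in\mf b\cap w^{-1}\mf bw$, and there $XY=w(YX)w^{-1}$.

(3) The linear combinations of the $n^2-n$ equations of $E$ are the functions (\ref{eqn:moment}) with $\xi,\eta\in\mf n$. The two displayed conditions say that the differential of such a function vanishes.
\end{proof}

\begin{prop}\label{prop:codim}
The variety $E_w$ is regular in codimension one. If $i<j$ is a non-inversion of $w$, then the divisor of $b_i-b_j$ on $E_w$ is irreducible, has multiplicity one, and is contained in $E_{w(i\,j)}$.
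\end{prop}
\begin{proof}
Consider the hyperplanes $b_k=b_l$ and $b_k=0$ in $\C^n$. By Lemma \ref{lem:basic}(1), the points of $E_w$ lying over two of them form a set of codimension at least two. Let $z=(X,Y)\in E_w$ be a closed point outside this set. In Lemma \ref{lem:basic}(3), the matrix $\xi$ commutes with $XY$, and $\eta$ commutes with $YX$. So if the $b_k(z)$ are distinct, then $\xi=\eta=0$, and $E$ is smooth at $z$.

Suppose that $b_i(z)=b_j(z)$ with $i<j$, and put $w'=w(i\,j)$. Any component $E_u$ through $z$ has $ub(z)=wb(z)$, so $u\in\{w,w'\}$. No $b_k(z)$ is zero, so $X$ is invertible. Thus $X\in BvB$ for some $v\in\{w,w'\}$ with $v\le w$, and we may assume that $X=v$. The space in Lemma \ref{lem:basic}(3) is then the kernel of $\opn{ad}(YX)$ on $\mf n\cap v^{-1}\mf nv$. The eigenvalues of this operator are the $b_k-b_l$, where $k<l$ runs over the non-inversions of $v$. Hence
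\begin{equation}\label{eqn:tangent}
\dim T_zE=N+1\quad\text{if } v(i)<v(j).
\end{equation}

If $v=w$, then $z\in E_w^\circ$ is a smooth point of $E_w$. Otherwise $v=w'<w$, and (\ref{eqn:tangent}) applies. The function $a_{w(i)}-b_i$ vanishes on $E_w$. On $E_v^\circ$ it equals $b_j-b_i$, so its differential on $T_zE$ is nonzero. Therefore $\dim T_zE_w\le N$, which proves the first assertion.

Now let $i<j$ be a non-inversion of $w$, so that $w'>w$. The discussion above applies to a general point $z$ of any component of the divisor of $b_i-b_j$, and it forces $v=w$. By Lemma \ref{lem:basic}(2), the divisor is irreducible of multiplicity one. By (\ref{eqn:tangent}), the reduced scheme $E$ is singular at $z$, although $E_w$ is smooth there. So a second component passes through $z$, and it must be $E_{w'}$.
\end{proof}

\section{The Cohen-Macaulay DG-ring of a permutation}\label{sec:dg}

In this section we construct the normalization of $E_w$ as a DG-ring. Fix a reduced expression $w=s_{i_1}\cdots s_{i_\ell}$, and put $P_i=B\cup Bs_iB$. Let
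\[
Z=Z_w=P_{i_1}\times^B\cdots\times^BP_{i_\ell}\times^B\mf b,\qquad
\pi[p_1,\dots,p_\ell,x]=p_1\cdots p_\ell x\in M,
\]
where $B$ acts on $\mf b$ by left multiplication. Then $Z$ is a subbundle of the trivial bundle $S\times M$ over the Bott-Samelson variety $S=P_{i_1}\times^B\cdots\times^BP_{i_\ell}/B$. So $Z$ is smooth and $\pi$ is projective. Put $d=\dim Z$.

The divisors $D_k=\{p_k\in B\}$ and $D'_j=\{x_{jj}=0\}$ form a simple normal crossing divisor $D$. It is stable under $B\times B$, and $\pi$ maps $Z\setminus D$ isomorphically onto $BwB$. Let $\Theta=T_Z(-\log D)$.

\begin{lem}\label{lem:canonical}
There are isomorphisms $\omega_Z\cong\cO(-D)$ and $\bigwedge^c\Theta\cong\Omega_Z^{d-c}(\log D)$.
\end{lem}
\begin{proof}
Let $F_1\subset\dots\subset F_n$ be the tautological flag on $S$. By \cite[Proposition 2.2.2]{BK}, we have $\omega_S\cong\cO(-\sum D_k)\otimes\bigotimes_j\det F_j$. Reading a matrix column by column identifies $Z$ with the total space of $\bigoplus_jF_j$. Hence $\omega_Z\cong\cO(-\sum D_k)$. The divisor $\sum D'_j=\dv(\det X)$ is principal, which gives the first isomorphism. Contraction with a generator of $\omega_Z(D)$ gives the second.
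\end{proof}

\begin{lem}\label{lem:vanish}
If $p+k>d$, then $\mrm H^k(Z,-)$ vanishes on
\[
\Omega^p_Z(\log D),\qquad \Omega^p_Z(\log D)(-D),\qquad\text{and, if $\ell>0$,}\quad\Omega^p_Z(\log(D-D_1)).
\]
\end{lem}
\begin{proof}
For $0\le r<n$, put $J_r(w)=w^{-1}\{r+1,\dots,n\}$. Let $f_r$ be the minor of $X$ with rows $r+1,\dots,n$ and columns $J_r(w)$. Consider a cell $BuB$ with $u\le w$. By the tableau criterion for the Bruhat order, $f_r$ is nowhere zero on this cell if $J_r(u)=J_r(w)$, and is identically zero on it otherwise. Since $f_0=\det X$, the function $f=\prod_rf_r$ vanishes on $Z$ exactly along $D$.

If $\ell>0$, put $v=s_{i_1}w$ and $f'=\prod_{r\ne i_1}f_r$. The only cells in $\pi(Z)$ on which $f'$ is nonzero are $BwB$ and $BvB$. A general point of $D_1$ maps to $BvB$. For $k\ge2$, the invertible matrices in $\pi(D_k)$ lie in the sets $P_{i_1}uB$ with $u<v$, and these meet neither cell. So $f'$ vanishes exactly along $D-D_1$.

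The $D_k$ generate $\opn{Pic}(S)$, so some combination $H$ of them is the pullback of an ample divisor on $S$. Choose $c\in\mathbb Q$ such that $D_1$ does not occur in $H-c\dv(f)$. For $e\gg0$, consider
\[
H+e\dv(f),\qquad H-e\dv(f),\qquad H-c\dv(f)+e\dv(f').
\]
The first two have support $D$, with all coefficients positive and all negative, respectively. The third has support $D-D_1$ and positive coefficients. Small positive multiples of them thus have the form $L+\sum\delta_iF_i$ with $0<\delta_i<1$, where $(F,L)$ is $(D,0)$, $(D,-D)$ and $(D-D_1,0)$, respectively.

Let $\bar Z\subseteq S\times\mathbb P(M\oplus\C)$ be the projective completion of the bundle $Z$. The closure of $D$ has simple normal crossings. The divisor $\bar Z\setminus Z$ is irreducible and is pulled back from $\mathbb P(M\oplus\C)$. So the closures of our three divisors are ample relative to $\mathbb P(M\oplus\C)$. Now apply (\ref{eqn:relEV}), and restrict to the affine open set $M$.
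\end{proof}

Every $X\in BwB$ can be written as $gwth$, with $g,h\in B$ unipotent and with a unique diagonal matrix $t=\opn{diag}(t_1,\dots,t_n)$. The $t_j$ are units on $Z\setminus D$. Introduce variables $\lambda_1,\dots,\lambda_n$, and put
\[
\mathcal Z=Z\times\opn{Spec}\C[Y,\lambda],\qquad P=\C[X,Y,\lambda].
\]
Then $\mathcal Z$ is projective over $P$. We use the same notation for a bundle on $Z$ and its pullback to $\mathcal Z$. The form
\[
\theta=\tr(Y\,dX)-\sum_j\lambda_j\,\frac{dt_j}{t_j}
\]
is a section of $\Omega^1_Z(\log D)$ over $\mathcal Z$.

\begin{dfn}
Let $\cK_w=\bigwedge^\bullet\Theta$ be the Koszul complex of $\theta$, placed in degrees $-d,\dots,0$. We set $A_w=\RG(\mathcal Z,\cK_w)$.
\end{dfn}

Since $\cK_w$ is a sheaf of commutative DG-algebras over $\C$, the Thom-Whitney construction \cite{NA} represents $A_w$ by a commutative DG-ring over $P$. Its total cohomology is finitely generated over $P$.

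\begin{thm}\label{thm:dg}
The DG-ring $A_w$ has cohomology only in degree $0$. The ring $\mrm H^0(A_w)$ is Cohen-Macaulay, and it is the normalization of $R_w$.
\end{thm}
\begin{proof}
By Lemmas \ref{lem:canonical} and \ref{lem:vanish}, the bundles $\bigwedge^c\Theta$ and $(\bigwedge^c\Theta)(-D)$ have no cohomology above degree $c$. Hence $A_w$ and $\RG(\mathcal Z,\cK_w(-D))$ have no cohomology in positive degrees. After truncating, we may assume that $A_w$ is non-positive.

We have $\cK_w^\vee\cong\cK_w[-d]$, $\dim\mathcal Z=d+N$ and $\dim P=n^2+N$. Grothendieck duality therefore computes the dualizing DG-module:
\[
\mrm R\opn{Hom}_P(A_w,P)\cong\RG(\mathcal Z,\cK_w(-D))[-n^2].
\]
It follows that $\opn{Ext}^i_P(A_w,P)=0$ for $i>n^2$.

Each $(\xi,\eta)\in\mf b\times\mf b$ defines a global section of $\Theta$. Its contraction with $\theta$ can be computed on $Z\setminus D$ using (\ref{eqn:moment}), and equals
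\begin{equation}\label{eqn:contract}
\tr(\xi XY)-\tr(\eta YX)-\sum_j\lambda_j(\xi_{w(j)w(j)}-\eta_{jj}).
\end{equation}
These functions are boundaries, so they vanish in $\mrm H^0(A_w)$. Their span is that of the equations of $E$ together with the $b_j-\lambda_j$ and $a_{w(j)}-\lambda_j$. So $\mrm H^0(A_w)$ is a finite $R$-algebra in which $a=wb$, and its dimension is at most $N$.

The function $f$ from Lemma \ref{lem:vanish} is invertible exactly over $Z\setminus D=BwB$. There $\theta$ is linear in $(Y,\lambda)$ and surjects onto the cotangent space. Hence it is a regular section with smooth zero scheme. By (\ref{eqn:contract}), this zero scheme is $E_w^\circ$. Thus $\mrm H^0(A_w)[1/f]=R_w[1/f]\ne0$.

Proposition \ref{prop:crit}, with $c=n^2$, now shows that $A_w$ is a Cohen-Macaulay ring of pure dimension $N$. Each of its associated primes lies over the generic point of a component of $E$ on which $a=wb$. By Lemma \ref{lem:basic}(2), this component is $E_w$. So $f$ is a non-zero-divisor on $A_w$, and
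\[
R_w\subseteq A_w\subseteq R_w[1/f].
\]
By Proposition \ref{prop:codim}, the first inclusion is an equality in codimension one. Serre's criterion shows that $A_w$ is normal.
\end{proof}

From now on we regard $A_w$ as a ring. The theorem shows that it does not depend on the reduced expression.

\begin{prop}\label{prop:descend}
Let $w=s_iv>v$. If $A_w=R_w$, then $A_v=R_v$.
\end{prop}
\begin{proof}
Choose a reduced expression of $w$ beginning with $s_i$. Then $D_1=Z_v$, and $D-D_1$ restricts to the boundary divisor of $Z_v$. Let $\bar\cK_w$ and $\bar\cK_v$ be the Koszul complexes obtained by setting $\lambda=0$. Both are defined by the regular form $\tr(Y\,dX)$. Restriction of logarithmic vector fields to $D_1$ therefore gives a surjection of sheaves of DG-algebras $\bar\cK_w\to\bar\cK_v$.

Under Lemma \ref{lem:canonical}, its component in degree $-c$ is, up to sign, the residue map along $D_1$. The kernel of this map is $\Omega_Z^{d-c}(\log(D-D_1))$. By Lemma \ref{lem:vanish}, the kernel complex has no hypercohomology in positive degrees. Taking $\mrm H^0$ and using base change, we obtain a surjection of $\C[X,Y]$-algebras
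\[
A_w/(b_1,\dots,b_n)\to A_v/(b_1,\dots,b_n).
\]
If $A_w=R_w$, it follows that $R$ surjects onto the right side. Since $A_v$ is a finite graded $R$-module, Nakayama's lemma gives $A_v=R_v$.
\end{proof}

\section{Hilbert series}\label{sec:hilb}

Our next goal is to show that the rings $A_w$, suitably shifted, together have the size of $R$. Give $X_{ij}$ the weight $\tau y_i/z_j$, give $Y_{ji}$ the weight $\tau z_j/y_i$, and give $\lambda_j$ the weight $q=\tau^2$. The corresponding torus acts on $\mathcal Z$, and $\theta$ has weight $q$. Let $h_w$ and $h_R$ be the characters of $A_w$ and $R$. They are power series in $\tau$ whose coefficients are Laurent polynomials in $y,z$.

Let $W$ permute the $y_i$, and put
\[
\Delta=\prod_{i,j}(1-\tau y_i/z_j)(1-\tau z_j/y_i),\qquad
\Pi_y=\prod_{i>j}(1-qy_i/y_j),\qquad \Pi_z=\prod_{i>j}(1-qz_i/z_j).
\]
Since $E$ is a complete intersection and $E_1=\mf b\times\mf b$, we have
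\[
h_R=\frac{\Pi_y\Pi_z}{\Delta},\qquad h_1=\frac{\varphi}{\Delta},\qquad\text{where }\varphi=\prod_{i>j}(1-\tau y_i/z_j)(1-\tau z_i/y_j).
\]
Put $\gamma_i=y_{i+1}/y_i$. The Demazure-Lusztig operators
\[
\mathsf T_i=\frac{1-q}{1-\gamma_i}+\frac{1-q\gamma_i^{-1}}{1-\gamma_i^{-1}}\,s_i
\]
satisfy the braid relations \cite{Lu}, so they define operators $\mathsf T_w$.

\begin{prop}\label{prop:hilb}
For every $w\in W$, we have $h_w=\Pi_y\,\mathsf T_w(h_1/\Pi_y)$.
\end{prop}
\begin{proof}
By Theorem \ref{thm:dg}, the character $h_w$ is an Euler characteristic. It equals
\[
\kappa\sum_c(-q)^c\,\chi\bigl(Z_w,\textstyle\bigwedge^c\Theta\bigr),
\]
where $\kappa$ is the character of $\C[Y,\lambda]$, which is symmetric in $y$.

Let $w=s_iv>v$, and consider $Z_w=P_i\times^BZ_v\to P_i/B=\mathbb P^1$. The divisor $D_1$ is the fiber over the base point $o$. So $\Theta$ is an extension of the pullback of $T_{\mathbb P^1}(-o)$ by the logarithmic tangent bundle along the fibers. Push forward to $\mathbb P^1$, and apply the fixed point formula in each $\tau$-degree. At $o$, the local coordinate has weight $\gamma_i$, and $T_{\mathbb P^1}(-o)$ has weight $1$. At $s_io$, these weights are $\gamma_i^{-1}$ and $\gamma_i$. Hence
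\[
h_w=\frac{1-q}{1-\gamma_i}\,h_v+\frac{1-q\gamma_i}{1-\gamma_i^{-1}}\,s_i(h_v).
\]
Since $\Pi_y/s_i(\Pi_y)=(1-q\gamma_i)/(1-q\gamma_i^{-1})$, this equals $\Pi_y\mathsf T_i(h_v/\Pi_y)$.
\end{proof}

\begin{thm}\label{thm:sum}
There is an equality $\sum_{w\in W}q^{m-\ell(w)}h_w=h_R$.
\end{thm}
\begin{proof}
We first recall the symmetrizer identity
\begin{equation}\label{eqn:sym}
\sum_wq^{m-\ell(w)}\mathsf T_w=\sum_{u\in W}u\circ\prod_{i>j}\frac{1-qy_i/y_j}{1-y_i/y_j}.
\end{equation}
For each $i$, the left side has the left factor $q+\mathsf T_i=(1+s_i)\circ\frac{1-q\gamma_i}{1-\gamma_i}$. So it is invariant under left multiplication by $W$, and it equals $\sum_uu\circ\psi$ for some rational function $\psi$. The element $w_0$ occurs only in $\mathsf T_{w_0}$, with coefficient $\prod_{i>j}(1-qy_j/y_i)/(1-y_j/y_i)$. This determines $\psi$ and proves (\ref{eqn:sym}).

By Proposition \ref{prop:hilb} and (\ref{eqn:sym}), it remains to show that
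\begin{equation}\label{eqn:alt}
\sum_{u\in W}u\left(\frac{\varphi}{\prod_{i>j}(1-y_i/y_j)}\right)=\Pi_z.
\end{equation}
The left side is the antisymmetrization of $\varphi\prod_iy_i^{n-i}$, divided by the Vandermonde determinant. Now $\varphi\prod_iy_i^{n-i}$ is a polynomial of degree at most $n-1$ in each $y_i$. So the left side of (\ref{eqn:alt}) does not depend on $y$.

Substitute $y_i=z_i/\tau$. The term indexed by $u$ contains the factor $\prod_{i>j}(1-z_{u(i)}/z_j)$, which vanishes unless $u=1$. The remaining term is $\Pi_z$.
\end{proof}

\section{Components and their unions}\label{sec:main}

For $\Omega\subseteq W$, let $I(\Omega)\subseteq R$ be the ideal of $E_\Omega$. The two main theorems follow from the next result.

\begin{thm}\label{thm:filt}
For every $w\in W$, we have $A_w=R_w$. If $w\notin\Omega$, and both $\Omega$ and $\Omega\cup\{w\}$ are upper sets, then $I(\Omega)/I(\Omega\cup\{w\})$ is a free $R_w$-module with basis $\sigma_w$.
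\end{thm}
\begin{proof}
Restriction to $E_w$ embeds $I(\Omega)/I(\Omega\cup\{w\})$ in $R_w\subseteq A_w$. We claim that
\begin{equation}\label{eqn:incl}
I(\Omega)/I(\Omega\cup\{w\})\subseteq\sigma_wA_w.
\end{equation}
The map $\opn{Spec}A_w\to E_w$ is finite, and is an isomorphism in codimension one. By Lemma \ref{lem:sigma} and Proposition \ref{prop:codim}, the divisor of $\sigma_w$ is a sum of distinct prime divisors, one for each non-inversion $i<j$ of $w$. The divisor belonging to $i<j$ lies in $E_{w(i\,j)}$, and $w(i\,j)\in\Omega$. So every element of $I(\Omega)$ vanishes along the divisor of $\sigma_w$. Since $A_w$ is normal, (\ref{eqn:incl}) follows.

Extend $\Omega\subset\Omega\cup\{w\}$ to a maximal chain of upper sets from $\emptyset$ to $W$. The corresponding ideals form a graded filtration of $R$, with one subquotient for each permutation. By (\ref{eqn:incl}), the character of the subquotient belonging to $v$ is at most $q^{m-\ell(v)}h_v$, coefficient by coefficient. By Theorem \ref{thm:sum}, these upper bounds add up to $h_R$. So every inclusion (\ref{eqn:incl}) is an equality.

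For $\Omega=\emptyset$ and $w=w_0$, this says that $R_{w_0}=A_{w_0}$. Every $v\ne w_0$ satisfies $s_iv>v$ for some $i$. Proposition \ref{prop:descend} and descending induction on length now give $R_v=A_v$ for all $v$.

Finally, no element of $\Omega$ is below $w$, so $\sigma_w\in I(\Omega)$ by Lemma \ref{lem:sigma}. The second assertion is then the equality in (\ref{eqn:incl}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorems \ref{thm:dg} and \ref{thm:filt}, the ring $R_w$ is normal and Cohen-Macaulay of dimension $N$. If $\Omega$ is an upper set, then $R/I(\Omega)$ has a finite filtration with subquotients $R_w$, for $w\in\Omega$. So it is Cohen-Macaulay.

The ring $R$ is reduced and Gorenstein by Classical Theorem \ref{cthm}. The ideals $I(\Omega)$ and $I(W\setminus\Omega)$ are therefore each other's annihilators. Linkage preserves the Cohen-Macaulay property \cite[Theorem 21.23]{Ei}, so $E_{W\setminus\Omega}$ is Cohen-Macaulay as well. This covers all lower sets.
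\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Apply Theorem \ref{thm:filt} along a maximal chain of upper sets from $\Omega$ to $W$. This gives $I(\Omega)=(\sigma_w\mid w\notin\Omega)$. If $w\ne w_0$, then $\sigma_w$ vanishes on the linear subspace $a=w_0b$ of $\C^n\times\C^n$. So it lies in the ideal generated by the $a_{n+1-j}-b_j$. These elements belong to $I(\{w_0\})$, so they generate it.
\end{proof}

Knutson's degeneration transfers this result to commuting matrices. The last sentence of the next corollary is already known (see \cite{SY}).

\begin{cor}\label{cor:comm}
Give $X_{ij}$ the weight $i+j$, and $Y_{ij}$ the weight $2n+1-i-j$. Let $J$ be the ideal generated by the entries of $XY-YX$. Then the initial ideal $\opn{in}(J)$ is generated by the initial forms of these entries, and $\C[X,Y]/\opn{in}(J)\cong R_{w_0}$. In particular, $\C[X,Y]/J$ is a normal Cohen-Macaulay domain.
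\end{cor}
\begin{proof}
The entries $(XY)_{ik}$ and $(YX)_{ik}$ have weights $2n+1+i-k$ and $2n+1+k-i$. So the initial forms say that $XY$ is upper triangular, that $YX$ is lower triangular, and that the two diagonals agree. After the substitution $(X,Y)\mapsto(Xw_0,w_0Y)$, these become the equations of $E_{w_0}$ in Theorem \ref{thm:B}. They therefore generate a prime ideal of dimension $N$ inside $\opn{in}(J)$.

The simultaneously diagonalizable pairs show that $J$, and hence $\opn{in}(J)$, has dimension at least $N$. So $\opn{in}(J)$ equals this prime ideal. The properties in the last sentence pass from an initial ideal to the homogeneous ideal itself.
\end{proof}

\section{The diagonal commutator scheme}\label{sec:diag}

This section is independent of the previous ones. Fix a nondegenerate invariant form on $\mf g$, and write $\mf g_\xi$ for the centralizer of $\xi$. The equations of $\cD$ are $\langle\xi,[x,y]\rangle=0$, for $\xi\in\mf h^\perp$. So their differentials are independent at $(x,y)$ exactly when
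\begin{equation}\label{eqn:smoothD}
\mf g_x\cap\mf g_y\cap\mf h^\perp=0.
\end{equation}
We use Richardson's theorem \cite{Ri}: the commuting variety of a reductive Lie algebra $\mf l$ is irreducible of dimension $\dim\mf l+\opn{rank}\mf l$.

\begin{lem}\label{lem:dual}
Let $\mf g$ be simple. Then
\[
\cD'=\{(x,\xi)\in\mf g\times\mf h^\perp\mid[x,\xi]=0\}
\]
has dimension $\dim\mf g$, and has exactly two components of that dimension.
\end{lem}
\begin{proof}
Partition $\cD'$ according to $\mf s=\mf h\cap\mf g_\xi$. This is an intersection of root hyperplanes, so there are finitely many parts. Fix $\mf s$, and let $\mf l=\mf s\oplus\mf l'$ be its centralizer, with $\mf l'$ semisimple. Let $L'$ be the adjoint group of $\mf l'$, and put $\mf h'=\mf h\cap\mf l'$. The possible $\xi$ form the open subset $U$ of $\mf l'\cap\mf h^\perp$ on which $\mf h'\cap\mf g_\xi=0$.

The action map $L'\times U\to\mf l'$ is smooth. Indeed, the orthogonal complement in $\mf l'$ of the image of its differential at $(1,\xi)$ is $\mf h'\cap\mf g_\xi$. Pull back the commuting variety of $\mf l'$ along this map. By Richardson's theorem, the set
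\[
C_U=\{(x,\xi)\in\mf l'\times U\mid[x,\xi]=0\}
\]
has pure dimension $\dim\mf l'$, and the pairs with $\xi$ regular semisimple in $\mf l'$ are dense in it. These pairs form a vector bundle over an open subset of $U$, so $C_U$ is irreducible.

For $\mf s=0$, the corresponding part of $\cD'$ is $C_U$. For $\mf s=\mf h$, it is $\mf g\times0$. Both are irreducible of dimension $\dim\mf g$. In every other case, $\xi\ne0$ and $\mf l\ne\mf g$. The subalgebra generated by $\mf l^\perp$ is then a nonzero ideal, so it is $\mf g$. Hence $\xi$ does not centralize $\mf l^\perp$. Since
\[
\mf g_\xi=\mf s\oplus(\mf l'\cap\mf g_\xi)\oplus(\mf l^\perp\cap\mf g_\xi),
\]
such a part has dimension less than $\dim\mf s+\dim\mf l'+\dim\mf l^\perp=\dim\mf g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The scheme $\cD$ is the product of an affine space and the schemes attached to the simple factors. So we may assume that $\mf g$ is simple, of rank $r$.

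The fiber of $\cD$ over $x$ is the kernel of $\opn{ad}x:\mf g\to\mf g/\mf h$. The fiber of $\cD'$ is the kernel of its transpose, whose dimension is smaller by $r$. Stratify $\mf g$ by irreducible sets on which the rank of this map is constant. Over each stratum, both families are vector bundles. By Lemma \ref{lem:dual}, the scheme $\cD$ has dimension $\dim\mf g+r$, with exactly two components of that dimension. It is defined by $\dim\mf g-r$ equations. So it is a complete intersection and has no other components.

One component is the commuting variety. Let $(e,h,f)$ be a principal $\mf{sl}_2$-triple with $h\in\mf h$. The point $(h,0)$ lies on the commuting variety, and $(e,f)$ lies on the other component. Both satisfy (\ref{eqn:smoothD}), because $\mf g_h=\mf h$. So $\cD$ is generically reduced, and hence reduced.
\end{proof}

\section{Some remarks on the conjectured equations}\label{sec:rem}

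We close by showing that the equations in (K1) and (K4) can be insufficient even set-theoretically. The first example adapts Mowlavi's counterexample \cite{Mo} to a conjecture of \cite{BHS}.

\begin{exa}
Let $n\ge4$. Take $w=4231$ and $v=1324$, both extended by fixed points, and let $F=\langle e_1,e_2\rangle$. On $E_w$ we have
\begin{equation}\label{eqn:extra}
X(YX-b_1)F\subseteq F.
\end{equation}
This condition is closed and $B\times B$-invariant, so it is enough to check it when $X=w$. There $(YX)_{12}=0$, since $w(1)>w(2)$. Hence $(YX-b_1)F\subseteq\langle e_2\rangle$, and $Xe_2=e_2$.

Now take $X=v$ and $Y=\opn{diag}(1,2,2,1,\dots,1)\,v^{-1}$. This point lies in $E$ and satisfies $a=wb$. It satisfies the rank conditions for $w$, because $v\le w$. However, $X(YX-b_1)e_2=e_3$, contrary to (\ref{eqn:extra}). So the point is not in $E_w$, and the first assertion of (K1) fails.
\end{exa}

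\begin{exa}
Let $n=4$, and put
\[
X_0=\begin{pmatrix}1&1\\-1&-1\end{pmatrix},\qquad X=X_0\otimes1,\qquad Y=1\otimes X_0.
\]
Then $[X,Y]=0$ and $X^2=Y^2=0$. The matrix in (K4) therefore has rank $3$, and its maximal minors vanish.

The $\C[X,Y]$-module $\C^4$ is cyclic, so the joint centralizer of $X$ and $Y$ has the basis $1,X,Y,XY$. The diagonals of these four matrices are linearly independent. Thus (\ref{eqn:smoothD}) holds, and $\cD$ is smooth at $(X,Y)$. So this point lies only on the commuting component, and (K4) fails.
\end{exa}

\end{document}
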